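\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{notation}[theo]{Notation}
\newtheorem{remark}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}

\title[Isomorphism of complete local rings]{About the isomorphism of complete local rings and of their fraction fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study to what extent a complete Noetherian local ring is determined by its truncations, or by the first-order theory of its fraction field. Macintyre asked whether two such rings are isomorphic when their truncations of every order are. Van den Dries proved this for residue fields algebraic over the prime field, and Gabber showed that it fails in general. We prove it for all finitely generated residue fields, and more generally for finitely generated extensions of algebraic fields, in equal and in mixed characteristic. For the same residue fields and in dimension at least two, we deduce the local analogue of Pop's conjecture: elementarily equivalent fraction fields of complete local domains are isomorphic.
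\end{abstract}

\maketitle

\section{Introduction.}
Let $(A,\m)$ and $(B,\n)$ be complete Noetherian local rings. We call the rings $A/\m^n$, $n\geq 1$, the \emph{truncations} of $A$. A.~Macintyre asked whether $A$ and $B$ are isomorphic as soon as $A/\m^n$ and $B/\n^n$ are isomorphic for every $n$ (see \cite{vdd}). These are isomorphisms of abstract rings: no base field is fixed, and no compatibility between different values of $n$ is assumed. By means of a variant of the strong approximation theorem of Pfister and Popescu \cite{pfister-popescu}, L.~van den Dries obtained:

\begin{theorem*}[\cite{vdd}]
The answer is positive if the residue field of $A$ is algebraic over its prime field.
\end{theorem*}

The same article contains examples, due to O.~Gabber, showing that the answer is negative for general residue fields. Rings with the same truncations are also studied, up to extension of scalars, in \cite{schoutens}. To our knowledge, the question has remained open for finitely generated residue fields, already for $\Q(t)$. The difficulty lies in the isomorphisms induced between the residue fields. For algebraic fields they form a compact space, so one can pass to a limit. For $\Q(t)$ they form an infinite discrete set.

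A related problem, known as Pop's conjecture \cite{pop}, asks whether a finitely generated field is determined by its first-order theory in the language of rings. P.~Dittmann and F.~Pop proved the following, the case of characteristic $2$ being obtained under an assumption of resolution of singularities:

\begin{theorem*}[\cite{dittmann-pop}]
Two elementarily equivalent finitely generated fields of characteristic different from $2$ are isomorphic.
\end{theorem*}

The local counterparts of the finitely generated fields are the fraction fields of complete local domains with finitely generated residue field, such as the finite extensions of $\mathbb{F}_p((x,y))$, of $\mathrm{Frac}\,\Z_p[[x]]$ or of $\Q(t)((x,y,z))$.

Let us call a field \emph{admissible} if it is finitely generated over an algebraic extension of its prime field. This covers the finitely generated fields, the algebraic ones, and the function fields over $\ol{\Q}$ or $\ol{\mathbb{F}}_p$. We treat the following three questions, with no restriction on the characteristic.

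\noindent$\bullet$ \textbf{Reconstruction of a complete local ring from its truncations.} We show that Macintyre's question has a positive answer for every admissible residue field (Theorem \ref{theo:trunc}). As in \cite{bdlvdd,denef-lipshitz}, an ultraproduct gives an exact solution over a larger residue field. The point is to come back to the original field. To this end we prove a version of Eisenstein's theorem for formal equations with parameters (Theorem \ref{theo:eisenstein}): the solution can be modified so that all its coefficients lie in one ring which is small enough to be specialized.

\noindent$\bullet$ \textbf{Definition of a complete local domain in its fraction field.} We show that a normal complete local domain is definable without parameters in its fraction field, whatever its singularities (Theorem \ref{theo:def}). For discrete valuation rings this goes back to a formula of J.~Robinson \cite{robinson}, and for regular rings of higher dimension to Jensen and Lenzing \cite{jensen-lenzing}. Related boundedness statements can be found in \cite{jwy,dwy}.

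\noindent$\bullet$ \textbf{Elementary equivalence versus isomorphism.} We show that a complete Noetherian local ring of dimension at least $2$ with admissible residue field is determined by its first-order theory among all complete Noetherian local rings (Theorem \ref{theo:ee}). We do not use \cite{dittmann-pop}. Instead, in the spirit of \cite{delon}, the second dimension serves to encode finite sets.

From the last two results we derive the local analogue of Pop's conjecture (Corollary \ref{coro:pop}).

\section{Preliminaries}\label{section:prelim}

Complete local rings are always assumed to be Noetherian. Tuples are underlined, and a bar denotes a residue class. For a field $k$, we denote by $k_0$ the algebraic closure of the prime field in $k$. Thus $k$ is admissible if and only if it is finitely generated over $k_0$. Such a field is countable, and it has a separating transcendence basis over the perfect field $k_0$.

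\begin{notation}
Let $k$ be a field of characteristic $p\geq 0$. If $p>0$, a \emph{Cohen ring} of $k$ is a complete discrete valuation ring $\Lambda$ with uniformizer $p$ and residue field $k$. If $p=0$, we set $\Lambda:=k$. In that case the $p$-adic topology is discrete, and $p$ is to be omitted from any list of generators of an ideal. By Cohen's structure theorem \cite[\S 29]{matsumura}, a complete local ring with residue field $k$ is a quotient of some $\Lambda[[\ul{x}]]$.
\end{notation}

\begin{lemma}\label{lemma:lift}
Let $k$ be admissible, with Cohen ring $\Lambda$, and let $\ul{t}\in\Lambda^s$ lift a separating transcendence basis of $k$ over $k_0$. Let $S$ be a ring which is separated and complete for an ideal $I$ containing $p$, and let $\sigma:k\to S/I$ be a homomorphism. For any $\ul{\tau}\in S^s$ lifting the image of $\ul{t}$ in $S/I$, there is a unique homomorphism $\Lambda\to S$ which lifts $\sigma$ and sends $\ul{t}$ to $\ul{\tau}$.
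\end{lemma}
\begin{proof}
The field $k$ is separable algebraic over the purely transcendental extension of the prime field generated by the residues of $\ul{t}$. Hence, for every $j$, the ring $\Lambda/p^j\Lambda$ is a filtered colimit of \'etale algebras over the polynomial ring $(\Z/p^j\Z)[\ul{t}]$. So the lifting exists and is unique modulo each $I^j$.
\end{proof}

\begin{lemma}\label{lemma:tower}
Let $k\subseteq L$ be a separable field extension, and let $\Lambda\subseteq V$ be Cohen rings lifting it. Suppose that $L$ is the union of $k$-subalgebras $\ol{D}_0\subseteq \ol{D}_1\subseteq\cdots$, each of which is a localization of a smooth $k$-algebra. Then there are $p$-adically complete Noetherian $\Lambda$-subalgebras $D_0\subseteq D_1\subseteq\cdots$ of $V$ such that, for every $i$:
\begin{enumerate}
\item the map $D_i/pD_i\to L$ is an isomorphism onto $\ol{D}_i$;
\item every $k$-homomorphism $\ol{D}_i\to k$ lifts to a $\Lambda$-homomorphism $D_i\to\Lambda$.
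\end{enumerate}
\end{lemma}
\begin{proof}
There is nothing to prove if $p=0$. Suppose that $p>0$. Smooth algebras lift along nilpotent thickenings. So $\ol{D}_i$ lifts to a $p$-adically complete flat $\Lambda$-algebra $D_i$, each $D_i/p^jD_i$ being a localization of a smooth $\Lambda/p^j\Lambda$-algebra. The ring $D_i$ is Noetherian and formally smooth over $\Lambda$ for the $p$-adic topology. This gives (2), as well as homomorphisms $D_i\to D_{i+1}$ lifting the inclusions. These are injective, being so modulo $p$.

The $p$-adic completion $V'$ of $\bigcup_i D_i$ is a Cohen ring of $L$ containing $\Lambda$. Since $L$ is separable over $k$, the ring $V'$ is formally smooth over $\Lambda$ \cite[\S 28]{matsumura}. So the identity of $L$ lifts to a $\Lambda$-homomorphism $V'\to V$, which is necessarily an isomorphism. We identify $V'$ with $V$.
\end{proof}

We will use the following two results.

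\begin{theo}[Popescu \cite{popescu}]\label{theo:popescu}
Let $E$ be a Henselian Noetherian local ring such that the fibres of $E\to\widehat{E}$ are geometrically regular. Let $c\geq 1$. Any solution in $\widehat{E}$ of a finite system of polynomial equations over $E$ is congruent, modulo the $c$-th power of the maximal ideal, to a solution in $E$.
\end{theo}

\begin{theo}[Kunz \cite{kunz}]\label{theo:kunz}
A Noetherian ring of prime characteristic $p$ which is a finite module over its subring of $p$-th powers is excellent. In particular, its formal fibres are geometrically regular.
\end{theo}

\section{A version of Eisenstein's Theorem for formal equations.}\label{section:eisenstein}

Eisenstein's theorem says that the coefficients of an algebraic series of $\Q[[x]]$ lie in a finitely generated ring. We need a statement of this kind for equations which are themselves given by power series.

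In this section $k$ is admissible, and $L$, $\Lambda$, $V$ and the $D_i$ are as in Lemma \ref{lemma:tower}. If $p>0$, we assume moreover that $[L:L^p]<\infty$. For $\ul{X}=(X_1,\ldots,X_\nu)$, we set:
$$E:=\bigcup_{i\geq 0}D_i[[\ul{X}]]\ \subseteq\ V[[\ul{X}]].$$
Such rings are close to the Weierstrass systems of \cite{denef-lipshitz}. The last part of the next proof is the classical Jacobian argument of \cite[\S 30]{matsumura}.

\begin{lemma}\label{lemma:excellent}
The ring $E$ is a Henselian regular local ring with completion $V[[\ul{X}]]$, and the fibres of $E\to V[[\ul{X}]]$ are geometrically regular.
\end{lemma}
\begin{proof}
The sequence $(p,\ul{X})$ is regular in $D_i[[\ul{X}]]$, and the quotient by it is the domain $\ol{D}_i$. So the localization $E_i$ of $D_i[[\ul{X}]]$ at this prime ideal is a regular local ring, with regular parameters $(p,\ul{X})$. It follows that the maps $E_i\to E_{i+1}$ are flat, and that the maximal ideal of $E_i$ generates that of $E_{i+1}$.

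An element of $D_i[[\ul{X}]]$ outside $(p,\ul{X})$ has a nonzero image in $L$. This image is invertible in some $\ol{D}_j$, so the element is invertible in $D_j[[\ul{X}]]$. Thus $E$ is the colimit of the $E_i$, and it is Noetherian by \cite[$0_{\mathrm{III}}$, 10.3.1.3]{ega}. It has the same quotients as $V[[\ul{X}]]$ by the powers of $(p,\ul{X})$. Hence $\widehat{E}=V[[\ul{X}]]$, and $E$ is regular. It is Henselian, since each $D_i[[\ul{X}]]$ is complete along $(p,\ul{X})$.

Let $\q$ be a prime ideal of $E$, with residue field $\kappa(\q)$. There are two cases.

Suppose that $\kappa(\q)$ has characteristic $p>0$. Let $e_1,\ldots,e_m$ be a basis of $L$ over $L^p$. Since $[k:k^p]<\infty$, the ring $\ol{D}_i$ is a finite module over $\ol{D}_i^{\,p}$. Writing its generators in this basis, we find $j$ such that $\ol{D}_i\subseteq\sum_l e_l\ol{D}_j^{\,p}$. Therefore $E/pE=\bigcup_i\ol{D}_i[[\ul{X}]]$ is generated, as a module over its $p$-th powers, by the elements $e_lX_1^{\beta_1}\cdots X_\nu^{\beta_\nu}$ with $0\leq\beta_1,\ldots,\beta_\nu<p$. Theorem \ref{theo:kunz} gives the result.

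Suppose that $\kappa(\q)$ has characteristic $0$. Let $h$ be the height of $\q$. The derivations $\partial/\partial X_j$ preserve $E$. Let $\rho$ be the rank over $\kappa(\q)$ of the matrix $(\partial f/\partial X_j)_{f\in\q,\,j}$. We claim that $\rho\geq h$. There are $\nu-\rho$ derivations $\sum_j a_j\,\partial/\partial X_j$, with $a_j\in E$, which preserve $\q$ and whose vectors of coefficients are linearly independent modulo $\q$. Let $\mathfrak{Q}$ be a minimal prime of $\q\widehat{E}$. By flatness, it lies over $\q$ and has height $h$. In the $\Q$-algebra $\widehat{E}_{\mathfrak{Q}}$, a derivation which preserves an ideal preserves its radical. So our derivations preserve $\mathfrak{Q}$, and they induce $\nu-\rho$ linearly independent continuous $V$-derivations of $\widehat{E}/\mathfrak{Q}$. This domain has characteristic $0$ and is finite over a subring $V[[Z_1,\ldots,Z_{\nu-h}]]$. Hence a continuous $V$-derivation is determined by its values at the $Z_j$. We get $\nu-\rho\leq\nu-h$, as claimed.

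Choose $f_1,\ldots,f_h\in\q$ having a Jacobian minor of order $h$ outside $\q$. They form a regular system of parameters of $E_\q$. For any prime $\mathfrak{Q}'$ of $\widehat{E}$ lying over $\q$, the same minor shows that they are part of a regular system of parameters of $\widehat{E}_{\mathfrak{Q}'}$. So the fibre at $\q$ is regular. It is geometrically regular, since $\kappa(\q)$ has characteristic $0$.
\end{proof}

\begin{theo}\label{theo:eisenstein}
Let $\ul{x}$ and $\ul{Y}=(Y_1,\ldots,Y_q)$ be tuples of indeterminates, let $F_1,\ldots,F_r\in D_0[[\ul{x},\ul{Y}]]$, and let $J$ be an ideal of $\Lambda[[\ul{x}]]$. Let $\ul{\eta}$ be a $q$-tuple of elements of $(p,\ul{x})V[[\ul{x}]]$ such that:
$$F_a(\ul{x},\ul{\eta})\in J\,V[[\ul{x}]],\qquad a=1,\ldots,r.$$
Then, for every $c\geq 2$, there exist an index $i$ and a $q$-tuple $\ul{\xi}$ of elements of $(p,\ul{x})D_i[[\ul{x}]]$ such that:
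$$F_a(\ul{x},\ul{\xi})\in J\,D_i[[\ul{x}]],\quad a=1,\ldots,r,\qquad\text{and}\qquad \ul{\xi}\equiv\ul{\eta}\mod (p,\ul{x})^cV[[\ul{x}]].$$
\end{theo}
\begin{proof}
Let $g_1,\ldots,g_m$ generate $J$. The system
\begin{equation}\label{equ:system}
F_a=\sum_{l=1}^m g_lH_{a,l}+\sum_{j=1}^q W_jG_{a,j},\qquad a=1,\ldots,r,
\end{equation}
is polynomial in the unknowns $H_{a,l}$, $W_j$, $G_{a,j}$. Its coefficients lie in the ring $E$ built on $\ul{X}=(\ul{x},\ul{Y})$. By hypothesis, it has a solution in $V[[\ul{x},\ul{Y}]]$ with $W_j=Y_j-\eta_j$. By Lemma \ref{lemma:excellent} and Theorem \ref{theo:popescu}, it has a solution in some $D_i[[\ul{x},\ul{Y}]]$ such that:
\begin{equation}\label{equ:congruence}
W_j\equiv Y_j-\eta_j\mod (p,\ul{x},\ul{Y})^cV[[\ul{x},\ul{Y}]].
\end{equation}
Recall that $D_i/pD_i$ embeds in $L$. So the $W_j$ lie in $(p,\ul{x},\ul{Y})D_i[[\ul{x},\ul{Y}]]$, and their Jacobian matrix with respect to $\ul{Y}$ is the identity modulo this ideal. The ring $D_i[[\ul{x}]]$ is complete along $(p,\ul{x})$. By the formal implicit function theorem, there is a tuple $\ul{\xi}$ in $(p,\ul{x})D_i[[\ul{x}]]$ with $W_j(\ul{x},\ul{\xi})=0$ for all $j$. It remains to substitute $\ul{\xi}$ for $\ul{Y}$ in (\ref{equ:system}) and (\ref{equ:congruence}).
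\end{proof}

\section{Reconstructing a complete local ring from its truncations}\label{section:trunc}

\begin{theo}\label{theo:trunc}
Let $(A,\m)$ and $(B,\n)$ be complete local rings such that $A/\m^n\cong B/\n^n$ for every $n\geq 1$. If their residue fields are admissible, then $A\cong B$.
\end{theo}

\begin{proof}
We first construct a homomorphism after an extension of the residue field. Then we shrink its ring of coefficients by Theorem \ref{theo:eisenstein}, and we specialize it.

Let $k'$ and $k$ be the residue fields of $A$ and $B$, and let $\Lambda'$ and $\Lambda$ be Cohen rings for them. The spaces $\m/(\m^2+pA)$ and $\n/(\n^2+pB)$ have the same dimension $\nu$. So we can write:
$$A=\Lambda'[[\ul{X}]]/(f_1,\ldots,f_r),\qquad B=\Lambda[[\ul{x}]]/J,\qquad J=(g_1,\ldots,g_m)\subseteq(p)+(\ul{x})^2,$$
where $\ul{X}$ and $\ul{x}$ are $\nu$-tuples. For a $\nu$-tuple of series in $\ul{x}$, we call \emph{linear part} the $\nu\times\nu$ matrix of the coefficients of $x_1,\ldots,x_\nu$, reduced modulo $p$.

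For $n\geq 2$, fix an isomorphism $A/\m^n\to B/\n^n$. It induces an isomorphism $\sigma_n:k'\to k$. By Lemma \ref{lemma:lift}, it lifts to a local homomorphism $\psi_n:\Lambda'[[\ul{X}]]\to\Lambda[[\ul{x}]]$. The linear part of $\psi_n(\ul{X})$ is invertible, and there are $h_{a,l,n}\in\Lambda[[\ul{x}]]$ such that:
\begin{equation}\label{equ:approx}
\psi_n(f_a)\equiv\sum_l g_l\,h_{a,l,n}\mod (p,\ul{x})^n.
\end{equation}

\smallskip
\noindent\textbf{Passing to the limit.} Let $\U$ be a nonprincipal ultrafilter on the integers $n\geq 2$. ``Almost all $n$'' refers to $\U$. The $p$-adic completion $\Lambda^*$ of the ultrapower $\Lambda^\U$ is a Cohen ring of $k^\U$ containing $\Lambda$. Taking the class of $(\psi_n(f))_n$ coefficient by coefficient, we get a local homomorphism:
$$\psi:\Lambda'[[\ul{X}]]\longrightarrow\Lambda^*[[\ul{x}]].$$
It induces $\sigma:=(\sigma_n)_n:k'\to k^\U$, and the linear part of $\psi(\ul{X})$ has a nonzero determinant $\Delta\in k^\U$. By (\ref{equ:approx}), we have $\psi(f_a)=\sum_l g_lh_{a,l}$ for some $h_{a,l}\in\Lambda^*[[\ul{x}]]$.

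Since $k$ and $k'$ are countable, $\Lambda$ and $\Lambda'[[\ul{X}]]$ have countable dense subsets. Choose a countable elementary subring of $\Lambda^*$ which contains the first of these subsets, the coefficients of the images under $\psi$ of the elements of the second one, and the coefficients of the $h_{a,l}$. Let $V$ be its $p$-adic closure. Then $V$ contains $\Lambda$, and it is a Cohen ring of a countable elementary subfield $L$ of $k^\U$. By continuity, $\psi$ takes its values in $V[[\ul{x}]]$, and:
\begin{equation}\label{equ:exact}
\psi(f_a)\in J\,V[[\ul{x}]],\qquad a=1,\ldots,r.
\end{equation}
The extension $k\subseteq L$ is separable, because $k\subseteq k^\U$ is. If $p>0$, we also have $[L:L^p]=[k:k^p]<\infty$.

\smallskip
\noindent\textbf{Choice of the rings $\ol{D}_i$.} For $\alpha\in k'_0$, the elements $\sigma_n(\alpha)$ are roots of a fixed polynomial over the prime field. So they take a single value for almost all $n$. The same holds for $\sigma_n^{-1}(\beta)$ when $\beta\in k_0$. Therefore $\sigma$ maps $k'_0$ isomorphically onto $k_0$.

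Write $k'=k'_0(\ul{z})$ for a finite tuple $\ul{z}$, and set $\Sigma:=\sigma(k'_0[\ul{z}]\setminus\{0\})$. Since $L$ is separable over $k$, any finitely generated $k$-subalgebra of $L$ becomes smooth after inverting one nonzero element. So the countable field $L$ is the union of a chain $C_0\subseteq C_1\subseteq\cdots$ of smooth $k$-algebras containing $\sigma(\ul{z})$, hence containing $\Sigma$. We set $\ol{D}_i:=\Sigma^{-1}C_i$. These rings contain $\sigma(k')$. We claim the following.

\smallskip
\noindent$(*)$ \emph{For every $i$, there is a $k$-homomorphism $\ol{\varepsilon}:\ol{D}_i\to k$ such that $\ol{\varepsilon}\circ\sigma:k'\to k$ is an isomorphism.}
\smallskip

Indeed, $C_i$ is a finitely presented $k$-subalgebra of $k^\U$. Represent its generators by sequences, including $\sigma(\ul{z})=(\sigma_n(\ul{z}))_n$ among them. For almost all $n$, the $n$-th terms satisfy the finitely many relations. We fix such an $n$, and get a $k$-homomorphism $\ol{\varepsilon}:C_i\to k$ which sends $\sigma(\ul{z})$ to $\sigma_n(\ul{z})$. Then $\ol{\varepsilon}\circ\sigma$ maps $k'_0[\ul{z}]$ onto $k_0[\sigma_n(\ul{z})]$, whose fraction field is $\sigma_n(k')=k$. These two affine domains have the same dimension, so this map is injective. Thus $\ol{\varepsilon}$ vanishes nowhere on $\Sigma$ and extends to $\ol{D}_i$. This proves $(*)$.

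Let $D_i\subseteq V$ be the rings given by Lemma \ref{lemma:tower}.

\smallskip
\noindent\textbf{The equations.} Let $\ul{t}\in(\Lambda')^s$ be as in Lemma \ref{lemma:lift}, and let $\ul{\tau}\in D_0^s$ lift the image of its residues under $\sigma$. Let $\ul{T}$ be an $s$-tuple of indeterminates. By that lemma, there is a homomorphism $\theta:\Lambda'\to D_0[[\ul{T}]]$ which lifts $\sigma$ and sends $\ul{t}$ to $\ul{\tau}+\ul{T}$. We extend it coefficientwise, and we set:
$$\ul{Y}:=(\ul{T},\ul{X}),\qquad F_a:=\theta(f_a)\in D_0[[\ul{Y}]],\qquad \ul{\eta}:=(\psi(\ul{t})-\ul{\tau},\ \psi(\ul{X})).$$
The entries of $\ul{\eta}$ lie in $(p,\ul{x})V[[\ul{x}]]$. The homomorphisms $f\mapsto\theta(f)(\ul{\eta})$ and $\psi$ agree on $\Lambda'$, by the uniqueness in Lemma \ref{lemma:lift}, and they agree on $\ul{X}$. So they are equal, and (\ref{equ:exact}) reads $F_a(\ul{\eta})\in J\,V[[\ul{x}]]$.

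We apply Theorem \ref{theo:eisenstein} with $c=2$. It provides a tuple $\ul{\xi}$ in $(p,\ul{x})D_i[[\ul{x}]]$, hence a homomorphism:
$$\chi:\Lambda'[[\ul{X}]]\longrightarrow D_i[[\ul{x}]],\qquad f\longmapsto\theta(f)(\ul{\xi}).$$
This homomorphism lifts $\sigma$ and sends each $f_a$ into $J\,D_i[[\ul{x}]]$. Moreover, $\chi(\ul{X})$ has the same linear part as $\psi(\ul{X})$. Increasing $i$, we may assume that $\Delta$ is invertible in $\ol{D}_i$.

\smallskip
\noindent\textbf{Specialization.} Take $\ol{\varepsilon}$ as in $(*)$, and lift it to a $\Lambda$-homomorphism $\varepsilon:D_i\to\Lambda$ by Lemma \ref{lemma:tower}. Applying $\varepsilon$ to the coefficients, we obtain a local homomorphism:
$$\varepsilon\circ\chi:\Lambda'[[\ul{X}]]\longrightarrow\Lambda[[\ul{x}]].$$
It induces an isomorphism of the residue fields, and the linear part of the image of $\ul{X}$ has determinant $\ol{\varepsilon}(\Delta)\neq 0$. By completeness, it is surjective. It sends each $f_a$ into $J$, so it induces a surjection $A\to B$. For every $n$, the induced surjection $A/\m^n\to B/\n^n$ is injective, since the two rings have the same finite length. So the kernel of $A\to B$ is contained in $\bigcap_n\m^n=0$.
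\end{proof}

\begin{remark}
The isomorphism that we obtain on the residue fields is not a limit of the $\sigma_n$. On the generators $\ul{z}$, it agrees with one of them. This is where finite generation is needed: in $(*)$, finitely many conditions on $n$ ensure that all of the infinitely many denominators in $\Sigma$ remain nonzero. By Gabber's examples \cite{vdd}, the hypothesis on the residue fields cannot be omitted.
\end{remark}

\section{Defining a complete local domain in its fraction field}\label{section:def}

In this section, $(R,\m)$ is a normal complete local domain which is not a field, and $K$ is its fraction field. By Cohen's structure theorem, $R$ is finite over a complete regular local subring $R_0$. We fix such a subring, with fraction field $K_0$, and we set $e:=[K:K_0]$. We also fix an integer $N\geq e+2$ which is invertible in $R$. We write $K^{(N)}$ for the set of $N$-th powers in $K$. By Hensel's lemma, $1+\m\subseteq K^{(N)}$.

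\begin{lemma}\label{lemma:fermat}
Let $u\in K\setminus R$ be such that $1+u^N\in K^{(N)}$. Then $u^{-1}\in R$.
\end{lemma}
\begin{proof}
Let $C\subseteq\mathbb{P}^2_{R_0}$ be the Fermat curve $X^N+Y^N=Z^N$. It is smooth and projective over $R_0$. On a geometric fibre, the canonical bundle is $\mathcal{O}(N-3)$. A subscheme of length $e\leq N-2$ of the plane imposes independent conditions on the forms of degree $N-3$. So, by Riemann--Roch, every line bundle of degree $e$ on a fibre has $h^0\leq 1$.

Write $1+u^N=w^N$. The point $P:=(1:u:w)\in C(K)$ pushes forward to an effective divisor $D$ of degree $e$ on the generic fibre $C_{K_0}$. Since $C$ is regular, $\mathcal{O}(D)$ extends to a line bundle $\mathcal{L}$ on $C$. By semicontinuity and the preceding bound, $\mathcal{L}$ has $h^0=1$ on every fibre. By Grauert's theorem \cite[III.12.9]{hartshorne}, $H^0(C,\mathcal{L})$ is free of rank one and commutes with restriction to the fibres. So a generator vanishes identically on no fibre. Its zero scheme is therefore finite over $R_0$, with generic fibre $D$.

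The point $P$ factors through this finite scheme, and $R$ is the integral closure of $R_0$ in $K$. Hence $P\in C(R)$. So $P=(a:b:c)$ with $a,b,c\in R$ not all in $\m$. Since $a^N+b^N=c^N$, one of $a$ and $b$ is a unit. As $u=b/a\notin R$, it is $b$.
\end{proof}

\begin{notation}
For a $4$-tuple $\ul{b}$ of elements of $K$, we set:
$$S_{\ul{b}}:=\left\{a\in K\ \middle|\ 1+b_ja^N\in K^{(N)}\text{ for } j=1,\ldots,4\right\}.$$
We say that $\ul{b}$ is \emph{suitable} if $S_{\ul{b}}$ is a subring with fraction field $K$, and if there is a nonzero $c\in S_{\ul{b}}$ with $1+c\,S_{\ul{b}}\subseteq K^{(N)}$. Let $\varphi_N(a)$ be the formula ``$a\in S_{\ul{b}}$ for some suitable $\ul{b}$''. It is a first-order formula of the language of rings, without parameters, and it depends only on $N$.
\end{notation}

\begin{theo}\label{theo:def}
There is a suitable tuple $\ul{b}$ such that $R=S_{\ul{b}}$. Moreover, the formula $\varphi_N$ defines $R$ in $K$.
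\end{theo}
\begin{proof}
If all the $b_j$ lie in $\m$, then $R\subseteq S_{\ul{b}}$. If $R$ is a discrete valuation ring, we take all the $b_j$ equal to a uniformizer, as in \cite{robinson}. For $a\notin R$, the valuation of $1+b_1a^N$ is congruent to $1$ modulo $N$. So $S_{\ul{b}}=R$.

Suppose that $\dim R\geq 2$. Then $R$ has infinitely many primes of height one. By the approximation theorem for Krull domains, there are $x,y\in\m$ lying in no common prime of height one, each of them having valuation $1$ at some such prime. In particular $x,y\notin K^{(N)}$. Set $\ul{b}:=(x,y,x^N,y^N)$, and let $a\in S_{\ul{b}}$. If $xa\notin R$, then $(xa)^{-1}\in R$ by Lemma \ref{lemma:fermat}. In the identity
$$1+xa^N=x\,a^N\left(1+x^{N-1}(xa)^{-N}\right),$$
the last factor then lies in $1+\m$. This gives $x\in K^{(N)}$, a contradiction. So $xa\in R$, and likewise $ya\in R$. Thus $a$ has no pole at any prime of height one, and $a\in R$ by normality.

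In both cases $R=S_{\ul{b}}$, and $\ul{b}$ is suitable, as any nonzero $c\in\m$ shows. It remains to prove that $S:=S_{\ul{b}'}$ is contained in $R$ for every suitable $\ul{b}'$. Let $c$ be as in the definition, for $\ul{b}'$. Choose a nonzero $d\in S$ such that $db_j\in S$ for all $j$. For $a\in S$, we have $b_j(cda)^N\in c\,S$, so $cda\in S_{\ul{b}}=R$. Applying this to the powers of $a$, we get $cd\,R[a]\subseteq R$. Since $R$ is Noetherian and normal, $a\in R$.
\end{proof}

\begin{ex}
For $R=\Q[[x,y]]$ we can take $e=1$ and $N=3$. Then $R$ consists of the $a\in\Q((x,y))$ such that $1+xa^3$, $1+ya^3$, $1+x^3a^3$ and $1+y^3a^3$ are cubes. For singular rings, the exponent in Lemma \ref{lemma:fermat} has to depend on $R$. Indeed, in the fraction field of the normal domain $\Q[[x,y,z]]/(x^N+y^N-z^N)$, $N\geq 2$, the element $u=y/x$ is such that $1+u^N$ is an $N$-th power, whereas neither $u$ nor $u^{-1}$ lies in the ring.
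\end{ex}

\section{Elementary equivalence implies isomorphism.}\label{section:ee}

In view of Theorem \ref{theo:trunc}, we have to recover the truncations of a ring from its theory. The main step is to express that given elements generate the residue field.

\begin{defi}
Let $(A,\m)$ be a Noetherian local ring. A \textbf{frame} of $A$ consists of a prime ideal $\p$, an ideal $\mathfrak{a}\supsetneq\p$, and two elements $x,y\in\m$ which form a regular sequence on the module $\mathfrak{a}/\p$.
\end{defi}

We give the two ideals by tuples of generators. Once the lengths of these tuples are fixed, being a frame is a first-order property.

For any frame, $\mathfrak{a}/\p$ is a nonzero torsion-free module over $A/\p$. So every prime of $A/\p$ containing $x$ and $y$ has height at least $2$, and in particular $\dim A\geq 2$. Conversely, a complete local ring $A$ of dimension at least $2$ has a frame. Indeed, take $\p$ with $\dim A/\p\geq 2$. The normalization of $A/\p$ is a finite module of depth at least $2$, and it is isomorphic to a nonzero ideal of $A/\p$.

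\begin{lemma}\label{lemma:finite}
Let $(\p,\mathfrak{a},x,y)$ be a frame of a Noetherian local ring $A$ with residue field $k$. For $h\in A\setminus\p$, set:
$$\Phi_h:=\{\ol{a}\in k\ |\ a\in A\ \text{ and }\ h\in(y-ax)A+\p\}.$$
The sets $\Phi_h$ are exactly the finite subsets of $k$.
\end{lemma}
\begin{proof}
We may assume that $\p=0$. For $a\in A$, the element $y-ax$ is a nonzero nonunit, so it lies in a prime of height one. If $\ol{a}\neq\ol{a'}$, no prime of height one contains both $y-ax$ and $y-a'x$, since it would contain $x$ and $y$. As $h$ lies in finitely many primes of height one, $\Phi_h$ is finite.

Now let $h=\prod_{j=1}^m(y-a_jx)$. If $y-ax$ divides $h$, a prime of height one containing $y-ax$ contains some $y-a_jx$, so $\ol{a}=\ol{a}_j$. Thus $\Phi_h=\{\ol{a}_1,\ldots,\ol{a}_m\}$.
\end{proof}

\begin{lemma}\label{lemma:gen}
For given lengths of the tuples, there is a first-order formula which, for any frame of any Noetherian local ring and any tuple $\ul{z}$ in that ring, expresses that the residues of $\ul{z}$ generate the residue field $k$ over $k_0$.
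\end{lemma}
\begin{proof}
By Lemma \ref{lemma:finite}, we can quantify over the finite subsets of $k$. Let $G\subseteq k$ be a definable set. An element $a$ lies in the subring generated by $G$ if and only if there is a finite set $\Phi\ni a$ with the following property: $a$ belongs to every $\Phi'\subseteq\Phi$ which contains $\Phi\cap(G\cup\{0,1\})$ and contains each element of $\Phi$ that is a sum, a difference or a product of two elements of $\Phi'$. Allowing quotients as well, we define the subfield generated by $G$.

In particular the prime field is definable. So is $k_0$, since a nonzero $a$ lies in $k_0$ if and only if $a^{-1}$ lies in the subring generated by the prime field and $a$. Finally, the subfield generated by $k_0$ and the residues of $\ul{z}$ is definable.
\end{proof}

\begin{theo}\label{theo:ee}
Let $A$ be a complete local ring of dimension at least $2$ with admissible residue field. Every complete local ring $B$ which is elementarily equivalent to $A$ is isomorphic to $A$.
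\end{theo}
\begin{proof}
Let $\m$, $\n$ be the maximal ideals and $k$, $l$ the residue fields of $A$, $B$. The ring $A$ has a frame and a tuple satisfying the formula of Lemma \ref{lemma:gen}. Hence so does $B$. Thus $\dim B\geq 2$ and $l$ is admissible, and the hypotheses are symmetric in $A$ and $B$.

The fields $k$ and $l$ are elementarily equivalent. So they have the same characteristic $p$, and the same polynomials over the prime field have a root in them. Therefore every finitely generated subfield of $k_0$ embeds in $l_0$, and by K\"onig's lemma so does $k_0$. Likewise $l_0$ embeds in $k_0$. An algebraic extension of the prime field has no proper self-embedding, so every embedding $k_0\to l_0$ is an isomorphism.

Fix $n\geq 1$. Let $\Lambda_0$ be a Cohen ring of $k_0$. By Lemma \ref{lemma:lift} with $s=0$, the inclusion $k_0\subseteq k$ lifts to $\Lambda_0\to A$. Choose a tuple $\ul{z}$ in $A$ whose first $\nu$ entries generate $\m$ and whose residues generate $k$ over $k_0$. Let $I$ and $P$ be the preimages of $\m^n$ and $\m$ under the map $\Lambda_0[\ul{Z}]\to A$, $\ul{Z}\mapsto\ul{z}$. Then:
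\begin{equation}\label{equ:presentation}
A/\m^n=(\Lambda_0[\ul{Z}]/I)_P.
\end{equation}

We choose finite sets of generators of $I$ and $P$ as follows. If $p=0$, their coefficients lie in $\Q[\alpha]$ for some $\alpha\in\Lambda_0=k_0$. If $p>0$, we have $p^n\in I$, so we can take their coefficients in $\Z[\alpha]$ for some root of unity $\alpha\in\Lambda_0$ of order prime to $p$. In both cases, the minimal polynomial $\mu$ of $\alpha$ over $\Q$ has only simple roots in the residue fields.

Let $k_1$ be the subfield of $k_0$ generated by $\ol{\alpha}$. It has finitely many embeddings in $l_0$. By K\"onig's lemma, there is a finite extension $k_2$ of $k_1$ in $k_0$ such that every embedding $k_1\to l_0$ which extends to $k_2$ extends to $k_0$. Consider the following conditions on an element $\beta$ and a tuple $\ul{w}$ of $B$:
\begin{enumerate}
\item $\mu(\beta)=0$, and some embedding $k_2\to l$ sends $\ol{\alpha}$ to $\ol{\beta}$;
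\item the first $\nu$ entries of $\ul{w}$ generate $\n$;
\item when $(\beta,\ul{w})$ is substituted for $(\alpha,\ul{Z})$, the chosen generators of $I$ take values in $\n^n$, and those of $P$ take values in $\n$;
\item the residues of $\ul{w}$ generate $l$ over $l_0$.
\end{enumerate}
By Lemma \ref{lemma:gen}, the existence of a frame and of such a pair $(\beta,\ul{w})$ is expressed by a first-order sentence. This sentence holds in $A$, hence in $B$.

By (1), there is an isomorphism $k_0\to l_0$ sending $\ol{\alpha}$ to $\ol{\beta}$. Its lifting $\Lambda_0\to B$ sends $\alpha$ to $\beta$, by the uniqueness in Hensel's lemma. We extend it to $\rho:\Lambda_0[\ul{Z}]\to B$ by $\ul{Z}\mapsto\ul{w}$. By (3) and (4), $\rho$ induces a surjection from the affine domain $\Lambda_0[\ul{Z}]/P$, with fraction field $k$, onto an affine domain with fraction field $l$. So the transcendence degree of $l$ is at most that of $k$. By symmetry they are equal, and this surjection is an isomorphism. Thus $\rho^{-1}(\n)=P$.

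By (\ref{equ:presentation}) and (3), $\rho$ now induces a local homomorphism $A/\m^n\to B/\n^n$. It is surjective by (2) and (4). By symmetry, there is also a surjection in the other direction. Both rings have finite length, so they are isomorphic. This holds for every $n$, and Theorem \ref{theo:trunc} gives $A\cong B$.
\end{proof}

Combining this with Section \ref{section:def}, we obtain the local analogue of Pop's conjecture.

\begin{coro}\label{coro:pop}
Let $K$ be the fraction field of a complete local domain of dimension at least $2$ with admissible residue field. Let $K'$ be the fraction field of any complete local domain of positive dimension. If $K$ and $K'$ are elementarily equivalent, then they are isomorphic.
\end{coro}
\begin{proof}
Let $R$ and $R'$ be the normalizations of the two domains. They are complete local domains, finite over the original ones. In particular $\dim R\geq 2$, and the residue field of $R$ is admissible. Choose an integer $N$ which is invertible in $R$ and in $R'$, and large enough for Theorem \ref{theo:def} to apply to both. The same formula $\varphi_N$, without parameters, defines $R$ in $K$ and $R'$ in $K'$. So $R$ and $R'$ are elementarily equivalent. By Theorem \ref{theo:ee} they are isomorphic, and so are their fraction fields.
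\end{proof}

\begin{remark}
The proof of Theorem \ref{theo:ee} does not apply in dimension $0$ or $1$, where there are no frames. In those dimensions the statement contains Pop's conjecture itself, as one sees on the rings $k$, and on the rings $k[[x]]$ in characteristic zero. On the other hand, Theorem \ref{theo:trunc} holds in every dimension.
\end{remark}

\end{document}
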